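\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\scalprod}[2]{\langle{#1},{#2}\rangle}

\newtheorem{Le}{Lemma}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{St}[Le]{Proposition}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Le]{Corollary}
\newtheorem{Rem}[Le]{Remark}
\newtheorem{Conj}{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Non-uniqueness for transport by a point vortex}
\author{Claude}
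\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the DiPerna--Lions theory does not extend to planar incompressible vector fields whose vorticity is a measure. The velocity field of a single point vortex of constant strength, moving along a suitable measurable path, transports the zero datum to a non-zero bounded solution. The proof is based on flat splittings of the vorticity and on Bellman functions for a random process that chooses these splittings.
\end{abstract}

\section{Introduction}
The theory of transport by non-smooth vector fields rests on bounds for the gradient of the velocity, and the bounds in~$L_1$ and in the space of measures are the delicate ones. Consider the Cauchy problem
\begin{equation}\label{Transport}
\partial_s\rho+\Div(u\rho)=0,\qquad \rho|_{s=0}=0,
\end{equation}
where~$\Div u=0$. DiPerna and Lions~\cite{DL} proved that its only bounded solution is zero when~$u\in L_1(W_1^1)$, and Ambrosio~\cite{Amb} proved the same when~$u\in L_1(\mathrm{BV})$. The examples of Aizenman~\cite{Aiz} and Depauw~\cite{Dep} show that some hypothesis of this kind is needed. For unbounded solutions, uniqueness fails even in the Sobolev class, see~\cite{MoSz}.

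In planar fluid dynamics one controls the vorticity rather than the full gradient. The velocity is then given by the Biot--Savart law
\begin{equation}\label{BiotSavart}
u=K*\omega,\qquad K(x)=\frac{x^\perp}{|x|^2},
\end{equation}
and~$\nabla u$ is a singular integral of~$\omega$. Bouchut and Crippa~\cite{BC} extended the estimates of~\cite{CDL} to summable~$\omega$, and Crippa, Nobili, Seis, and Spirito~\cite{CNSS} proved uniqueness of bounded solutions in that case. The case where~$\omega$ is a finite measure, which is the regularity of vortex sheets~\cite{Del} and of point vortices, was left open in~\cite{BC}; see also the survey~\cite{AC}. To the best of our knowledge, it has remained open since. Nguyen~\cite{Ng} proved well-posedness of the flow for singular integrals of~$\mathrm{BV}$ functions. He also found a non-unique flow for a field whose gradient is a singular integral of measures, with kernels more general than the one coming from~\eqref{BiotSavart}. For point vortices, uniqueness is known when their paths are sufficiently regular, see~\cite{LM}, \cite{CLMN}, and~\cite{MiSh}. We answer the question in the negative.

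\begin{Th}\label{Main}
There exists a bounded Borel function~$z\colon[0,1]\to\R^2$ such that the problem~\eqref{Transport} with~$u(s,x)=K(x-z(s))$ has a non-zero bounded weak solution with compact support.
\end{Th}

Thus, uniqueness fails for a vorticity that is non-negative, has constant mass, and is a single atom at each time. The path~$z$ is only measurable, and we do not claim that~$u$ solves the Euler equations. It is instructive to compare the theorem with Bressan's mixing problem~\cite{Bre}. Bou-Rabee and Cooperman~\cite{BRC} recently showed that mixing to a small scale may have~$\mathrm{BV}$ cost less than the conjectured logarithm. That cost still tends to infinity as the scale decreases, by Ambrosio's theorem (see~\cite{HS} for a quantitative version). When the cost is measured by the vorticity, a finite amount suffices to pass through all the scales.

Our construction has a parallel in Stolyarov's paper~\cite{Sto} on trace inequalities for martingales. There, a splitting is either convex, and then it increases the~$L_1$ norm, or flat, and then it is free. A non-negative product martingale built of flat splittings acts on every scale while its norm stays constant; this is the source of the counterexamples in~\cite{Sto}. The estimates are proved by means of Bellman functions, whose discrepancy under a single splitting is under control. Both ideas have analogs here, and we borrow the terminology, though no statement of~\cite{Sto} is used. For us, a flat splitting replaces a vortex by a sequence of nearby vortices of the same sign and the same total duration. We iterate such splittings so that the vortices of each generation visit almost all the particles, and each generation stretches the fluid more than it reduces the scale.

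Several other ingredients are classical. Stirring by a vortex that jumps between fixed positions is due to Aref~\cite{Aref}. The growth of vectors under isotropic random matrices goes back to Furstenberg~\cite{Fur}, and the modulated energy is used as in~\cite{Brenier}. The logarithm of the distance to a transported set served as a functional in~\cite{Coo}.

Section~\ref{S2} introduces the model. In Section~\ref{S3} we construct a finite sequence of vortices that stretches the fluid as much as we wish. Section~\ref{S4} describes the recursion and states the main step, Theorem~\ref{Step}, which is proved in Section~\ref{S5}. In the last section we derive Theorem~\ref{Main}, give a consequence for the ordinary differential equation, and formulate a conjecture.

\section{Words of twists}\label{S2}
We identify~$\R^2$ with~$\mathbb C$, set~$K(0)=0$, and write~$B_r(x)$ for open discs, $B_r=B_r(0)$. The notation~$A\lesssim B$ means~$A\leq CB$ with an absolute constant~$C$. The flow of~$K(\cdot-z)$ during the time~$\gamma$ is the \emph{twist}
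\[
x\mapsto z+e^{i\gamma/|x-z|^2}(x-z).
\]
It is an area preserving homeomorphism, smooth outside~$z$.

\begin{Def}
A \emph{word}~$w$ is a finite sequence of pairs~$(z_j,\gamma_j)\in\R^2\times(0,\infty)$. The points~$z_j$ are its \emph{centers}, and~$|w|=\sum\gamma_j$ is its \emph{duration}. We perform the twists one after another. The position of the vortex at the time~$s\in[0,|w|]$ is denoted by~$z^w(s)$, the flow by~$X^w_s$, and the final map by~$T^w$. The \emph{copy} of~$w$ with parameters~$(z,r,\theta)$ consists of the pairs~$(z+re^{i\theta}z_j,r^2\gamma_j)$. A word is \emph{normalized} if~$|w|=1$ and its centers lie in~$B_1$.
\end{Def}
The flow of a copy is conjugate to the original one by the similarity~$y\mapsto z+re^{i\theta}y$.

\begin{Le}\label{Far}
Let~$T$ be the final map of a copy of a normalized word. Then
\begin{equation}\label{Displ}
|T(x)-x|\lesssim\frac{r^2}{r+|x-z|},\qquad x\in\R^2,
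\end{equation}
and the same is true at intermediate times. The particles starting on~$\partial B_{10r}(z)$ move by less than~$r$. If~$|x-z|\geq10r$, then
\begin{equation}\label{Expansion}
\begin{aligned}
T(x)&=x+r^2K(x-z)+O(r^3|x-z|^{-2}),\\
DT(x)&=I+r^2DK(x-z)+O(r^3|x-z|^{-3}),\qquad D^2T(x)=O(r^2|x-z|^{-3}).
\end{aligned}
\end{equation}
\end{Le}
\begin{proof}
We may assume~$z=0$, $r=1$, $\theta=0$. A particle starting at~$|x|\geq10$ has speed at most~$(|x|-2)^{-1}$, and its velocity is~$K(x)+O(|x|^{-2})$. This and the differentiated equation of motion give~\eqref{Expansion}. The other particles are enclosed by the image of~$\partial B_{10}$.
\end{proof}
In particular, for~$r\leq1/2$,
\begin{equation}\label{Integrated}
\int_{B_{11}}|T(x)-x-r^2K(x-z)|\,dx\lesssim r^3\log\frac1r,\qquad\int_{B_{11}}|T(x)-x|^{3/2}dx\lesssim r^3.
\end{equation}

\begin{Rem}\label{Cluster}
If all the centers of a word lie in~$B_\delta(z)$, then~$\big|\frac{d}{ds}|X_s-z|^3\big|\lesssim\delta$ while~$|X_s-z|\geq2\delta$. Hence, for a fixed duration~$\gamma$, the final map converges as~$\delta\to0$ to the twist~$(z,\gamma)$, in~$C^1$ on compact subsets of~$\R^2\setminus\{z\}$ and uniformly with respect to the word.
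\end{Rem}

We measure how close a particle comes to the vortex by the quantity
\[
\N^w(a)=\int_0^{|w|}\frac{ds}{|X^w_s(a)-z^w(s)|^2}+\sup_s\log^+\frac1{|X_s^w(a)-z^w(s)|}.
\]
It is subadditive with respect to concatenation.

\begin{Le}\label{Linearization}
Let~$\N=\N^w(a)$ be finite. Put~$L=DT^w(a)$, $x=T^w(a)$, $x'=T^w(a')$, and assume~$|x-x'|\leq1$. Then
\begin{equation}\label{Crude}
\log\|L\|\leq\N,\qquad|x-x'|\leq2e^{5\N}|a-a'|.
\end{equation}
For every~$k$ there is~$\delta(k)>0$, independent of~$w$, such that~$\N\leq k$ and~$|x-x'|\leq\delta(k)$ imply~$|a-a'|\geq\frac12|L^{-1}(x-x')|$.
\end{Le}
\begin{proof}
We have~$\|DK(x)\|=|x|^{-2}$, which gives the first inequality. The trajectory of~$a$ stays at the distance at least~$e^{-\N}$ from the vortex. If~$|a-a'|\leq\frac12e^{-5\N}$, Gronwall's lemma shows that the two trajectories stay within~$e^{4\N}|a-a'|$ of each other. Otherwise, the second inequality is trivial. The same argument backwards in time, with~$|D^2K(x)|\lesssim|x|^{-3}$, bounds the second derivatives of the inverse map on~$B_{\frac12e^{-5k}}(x)$ in terms of~$k$. Since~$\|L\|\leq e^k$, Taylor's formula gives the last assertion.
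\end{proof}

For a matrix~$L$ with~$\det L=1$ we have~$\|L^{-1}\|=\|L\|$ and (see, e.g.,~\cite{AB})
\begin{equation}\label{Lambda}
\lambda(L):=\frac1{2\pi}\int_0^{2\pi}\log|Le^{i\theta}|\,d\theta=\log\frac{\|L\|+\|L\|^{-1}}2.
\end{equation}
Thus,~$0\leq\lambda(L)\leq\log\|L\|\leq\lambda(L)+\log2$ and~$\lambda(L)\lesssim\|L-I\|^2$.

\section{Stretching at many scales}\label{S3}
The particle that sits at~$z_j$ during the~$j$-th twist will be called the~$j$-th \emph{marked particle}. A word is \emph{generic} if its marked particles are distinct. Let~$Z^w$ be the set of their final positions.

\begin{St}\label{Stirrer}
For every~$J$ there exists a generic normalized word~$p$ with centers in~$B_{1/2}$ such that
\begin{equation}\label{StirrerBounds}
\int_{B_{10}}\lambda(DT^p)\geq J,\qquad\int_{\R^2}\log^+\frac1{\dist(x,Z^p)}\,dx\lesssim1.
\end{equation}
\end{St}
\begin{proof}
For a normalized word~$w$, let~$\Lambda(w)=\int_{\R^2}\lambda(DT^w)$. This integral is finite, since~$\log\|DT^w\|$ is locally summable and, by~\eqref{Expansion}, the complement of~$B_{10}$ contributes~$O(1)$. Given a generic~$w$, we will find a generic~$w'$ with centers in~$B_{1/2}$ that satisfies the second inequality in~\eqref{StirrerBounds} and has~$\Lambda(w')\geq\Lambda(w)+c$, where~$c>0$ is absolute. It will remain to iterate, starting from a single twist.

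Let~$m$ be a large integer, $r=m^{-1/2}$, $\delta=r^{1/12}$, and~$D=B_\delta$. Let~$w'$ be the concatenation of~$m$ copies of~$w$ with parameters~$(z,r,\theta)$, where all the~$z\in D$ and the~$\theta$ are independent and uniformly distributed. Almost surely,~$w'$ is generic. Its centers lie in~$B_{2\delta}$. By Remark~\ref{Cluster},~$Z^{w'}\subset B_b$ with~$b\lesssim\delta^{1/3}$. Since this set has~$C_wm$ points, the part of the second integral in~\eqref{StirrerBounds} taken over~$B_{2b}$ is at most~$C_wb^2\log m$, which tends to zero. Outside~$B_{2b}$, the integrand is at most~$\log^+(2/|x|)$. This proves the second inequality.

By the same remark, the annulus~$B_2\setminus B_1$ contributes at least an absolute constant~$2c$ to~$\Lambda(w')$. As~$\lambda\geq0$, it suffices to show that
\begin{equation}\label{Inner}
\E\int_D\lambda(DT^{w'})\geq\Lambda(w)-o(1),\qquad m\to\infty.
\end{equation}
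Let~$D_i\subset B_{11}$ be the image of~$D$ after~$i$ copies. The field~$K*\chi_D$ is orthogonal to~$x$. Therefore, by~\eqref{Integrated}, each copy increases the expectation of~$\int_{D_i}|x|^2$ by at most~$Cr^3\log(1/r)$. Since
\[
\int_{D_i}|x|^2-\int_D|x|^2\geq\frac{|D_i\setminus D|^2}{2\pi},
\]
we get~$\E|D_i\setminus D|\lesssim r^{1/3}=\delta^4$ for all~$i\leq m$.

Fix a point~$x$ and a unit vector~$v$, and let~$T$ be the map of one random copy. Assume~$|x|<\delta-\sqrt r$. By~\eqref{Lambda}, the centers~$z\in B_{\sqrt r}(x)$ contribute~$r^2|D|^{-1}\int_{B_{1/\sqrt r}}\lambda(DT^w)$ to~$\E\log|DT(x)v|$. For the other centers,
\begin{equation}\label{FarVector}
\log|DT(x)v|=r^2\scalprod{DK(x-z)v}{v}+O(r^3|x-z|^{-3}).
\end{equation}
The main term integrates to zero over~$z\in D\setminus B_{\sqrt r}(x)$, because~$K*\chi_D$ is a rigid rotation in~$D$. Thus,
\[
\E\log|DT(x)v|\geq r^2|D|^{-1}\big(\Lambda(w)-C\sqrt r\big).
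\]
For arbitrary~$x$, the same expectation is at least~$-C_wr^2|D|^{-1}\log(1/r)$. We apply these bounds at each step to the current position and direction of a transported vector, sum over the~$m$ steps, and integrate over the initial positions in~$D$ and the initial directions. The left hand side of~\eqref{Inner} is then at least
\[
\Lambda(w)-C\sqrt r-C_w(\delta^2+\sqrt r/\delta)\log(1/r).\qedhere
\]
\end{proof}

\section{Setting of the recursion}\label{S4}
We choose the parameters in the following order: a small absolute constant~$\eps$; large absolute constants~$C_1$ and~$C_2$; a large absolute constant~$J$; a word~$p=((z_j,\gamma_j))_j$ from Proposition~\ref{Stirrer}; a large number~$\sigma$. The constants hidden in~$\lesssim$ may depend on~$\eps,C_1,C_2$, but not on~$J$, $p$, or~$\sigma$. Constants that depend on~$p$ are denoted by~$C_p$.

\begin{Def}\label{Admissible}
A word~$w$ with~$\sigma/2\leq|w|\leq\sigma$ is \emph{admissible} if its centers and all the sets~$X^w_s(\bar B_1)$ lie in~$B_2$ and, with~$\Omega=T^w(\bar B_1)$,
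\begin{equation}\label{Exterior}
\int_{\R^2\setminus\Omega}\Big(\log^+\frac1{\dist(x,\Omega)}\Big)^2dx\leq C_2\sigma^2,\qquad\int_{|a|>1}\N^w(a)^{4/3}da\leq\sigma^4.
\end{equation}
\end{Def}
The single twist~$(0,\sigma)$ is admissible. Given an admissible word~$w$, we split the word~$p$: its~$j$-th twist is replaced by the copy of~$w$ with parameters~$(z_j,\rho_j,0)$, where~$\rho_j^2=\gamma_j/|w|$. The resulting word~$\tilde p$ is normalized. Let~$\tilde T$ be its final map. Let~$G_j\subset B_{10}$ be the set of initial positions of the particles that lie in~$\bar B_{\rho_j}(z_j)$ when the~$j$-th copy starts. Put~$G=\bigcup G_j$ and
\[
g(y)=\log^+\frac1{\dist(\tilde T(y),\tilde T(G))},\qquad y\notin G.
\]
The function~$g$ vanishes outside~$B_{20}$.

\begin{Le}\label{Substitution}
If~$\sigma$ is sufficiently large, the following holds for all admissible~$w$. The sets~$G_j$ are disjoint, so~$|G|=\kappa:=\pi/|w|$. The natural map~$G_j\to\bar B_{\rho_j}(z_j)$ is~$C_p$-bi-Lipschitz. Moreover,
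\begin{equation}\label{Dressed}
\int\limits_{B_{10}\setminus G}\lambda(D\tilde T)\geq J-1,\quad\int\limits_{G^c}g\lesssim1,\quad\int\limits_{G^c}g^2\lesssim\sigma,\quad\int\limits_{B_{10}\setminus G}(\N^{\tilde p})^{4/3}\leq\sigma^4.
\end{equation}
\end{Le}
\begin{proof}
Let~$\sigma\to\infty$; all the limits below are uniform in~$w$. By Remark~\ref{Cluster}, the map of the~$j$-th copy converges to the~$j$-th twist in~$C^1$ away from~$z_j$. The word~$p$ is generic. Hence, in a fixed neighborhood of~$z_j$, the inverse of the composition of the preceding copies and the composition~$S_j$ of the subsequent ones converge in~$C^1$ to the corresponding diffeomorphisms for~$p$. This proves the statements about~$G_j$. It also shows that~$\tilde T\to T^p$ in~$C^1$ away from the marked particles, which gives the first inequality in~\eqref{Dressed}.

We estimate~$g$ in the variable~$x=\tilde T(y)$. The set~$\tilde T(G_j)$ lies in~$S_j(B_{2\rho_j}(z_j))$ and shrinks to a point of~$Z^p$. Outside~$O_j=S_j(B_{4\rho_j}(z_j))$, we have~$\dist(x,\tilde T(G_j))\geq|x-S_j(z_j)|/C_p$. Therefore, the integrals of~$g$ and~$g^2$ over the complement of~$\bigcup O_j$ converge to those of~$\log^+(1/\dist(x,Z^p))$ and of its square. The first limit is~$O(1)$, and the second is at most~$C_p$. If~$x=S_j(z_j+\rho_jx')$ with~$x'\in B_4$, then
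\[
g\leq C_p+\log\frac1{\rho_j}+\log^+\frac1{\dist(x',\Omega)}.
\]
Since~$\sum\rho_j^2\leq2/\sigma$, the first bound in~\eqref{Exterior} shows that~$\bigcup O_j$ contributes~$O(1)$ to the integral of~$g$ and~$O(\sigma)$ to that of~$g^2$.

Finally, by subadditivity and the second bound in~\eqref{Exterior}, the last integral in~\eqref{Dressed} is at most~$C_p\sum_j(\rho_j^2\sigma^4+\log^{4/3}(1/\rho_j))\leq C_p\sigma^3$.
\end{proof}

Now we assemble a new word~$w'$ from copies of~$\tilde p$. They are placed so that the corresponding copies of~$G$ consist of different particles. We use a Markov jump process with an auxiliary time~$t$. Its state includes the word built so far, the image~$\Omega_t$ of~$\bar B_1$, and an open set~$F_t\subset\Omega_t$ occupied by the \emph{fresh} particles. Initially,~$F_0$ is~$B_1$ minus the lines of a square grid of mesh~$\mu=e^{-C_1\sigma}$. Fix a small~$\eta>0$ and put
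\[
d_t(z)=\dist(z,F_t^c),\qquad E_t=\{d_t>\eta\},\qquad r=r_t(z)=\eps d_t(z).
\]
An \emph{event}~$(z,\theta)$ occurs with the intensity
\begin{equation}\label{Intensity}
\chi_{E_t}(z)\,r_t(z)^{-2}\,dz\,\frac{d\theta}{2\pi}\,dt.
\end{equation}
At this event, we append the copy of~$\tilde p$ with parameters~$(z,r,\theta)$ to the word. A particle located at~$x$ has the local coordinate~$y=e^{-i\theta}(x-z)/r$. If~$y\in G$, the particle is \emph{captured} and ceases to be fresh. Note that such a particle was fresh, since~$10\eps<1$. The components of~$F_t$ have area at most~$\mu^2$, so~$d_t\leq\mu$. The total intensity is finite.

We stop at a fixed time~$t_*$, or earlier if~$\Omega_t\not\subset B_{3/2}$. After the stopping time, we set~$F_t=E_t=\varnothing$. By~\eqref{Displ}, the centers of~$w'$ and all the sets~$X_s^{w'}(\bar B_1)$ lie in~$B_2$. An event has duration~$r^2$ and captures the area~$\kappa r^2$. Thus,
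\begin{equation}\label{Flat}
|w'|=\sum r^2=|w|\cdot\frac{\text{captured area}}{\pi}\leq|w|.
\end{equation}
This identity expresses the flatness of the splitting.

For a particle with the initial position~$a$, let~$L(a)$ and~$\N(a)$ be the derivative of the final map and the quantity~$\N$ for the part of~$w'$ that precedes its capture (for the whole word if it is never captured). If it is captured, let~$r(a)$, $\theta(a)$, and~$y(a)$ be the corresponding parameters and the local coordinate.

\begin{Th}\label{Step}
Let~$w$ be admissible, let~$\beta>0$, and let~$\mathbf n$ be a Borel field of unit vectors on~$G$. There exist~$t_*$, $\eta$, and a realization of the process such that~$w'$ satisfies~\eqref{Exterior}, the set~$\mathcal C$ of captured particles has area at least~$\pi(1-\beta)$, and
\begin{align}
&\int_{\mathcal C}\log\frac1{r(a)}\,da\lesssim\sigma,\label{Gap}\\
&\int_{B_1}\log\|L(a)\|\,da\geq\frac J4|w'|-1,\label{Gain}\\
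&\int_{\mathcal C}\log\frac{\|L(a)\|}{|L(a)^{-1}e^{i\theta(a)}\mathbf n(y(a))|}\,da\lesssim1,\label{Angle}\\
&\|\N\|_{L_{4/3}(B_1)}\leq\sigma^5.\label{UI}
\end{align}
\end{Th}
The point is that the loss of scale~\eqref{Gap} does not depend on~$J$, whereas the stretching~\eqref{Gain} grows with~$J$.

\section{Proof of Theorem~\ref{Step}}\label{S5}
We often omit the index~$t$, and~$T$ denotes the map of the current event. The \emph{discrepancy} of a predictable increment~$\xi=\xi(z,\theta)$ is
\[
\D[\xi]=\int_E\frac1{2\pi}\int_0^{2\pi}\xi\,d\theta\,\frac{dz}{r(z)^2}.
\]
The sum of~$\xi$ over the events minus~$\int\D[\xi]\,dt$ is a martingale~$m_t$. By the Burkholder--Davis--Gundy inequality,
\begin{equation}\label{BDG}
\E\sup_t|m_t|^q\lesssim\E\int\D[|\xi|^q]\,dt,\qquad q=4/3,\ 2.
\end{equation}
We call an assertion \emph{likely} if its probability is at least~$0.99$. There will be fewer than twenty such assertions, so they hold simultaneously for some realization. The symbol~$o(1)$ refers to~$\eta\to0$, with~$t_*$ fixed.

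The function~$r(\cdot)$ is~$\eps$-Lipschitz. Hence, for fixed~$x\in F$ and~$\theta$, the local coordinate is a bi-Lipschitz function of~$z$ on the set~$\{|y|\leq20\}$, and
\begin{equation}\label{Change}
r(z)^{-2}dz=(1+O(\eps))\,dy
\end{equation}
with an absolute constant. If~$d_t(x)>2\eta$, all the corresponding points~$z$ lie in~$E$.

Let~$\M$ be the Hardy--Littlewood maximal operator. Define
\[
h(x)=\chi_F(x)+\sup_{R>0}\Big|\int_{E\setminus B_R(x)}DK(x-z)\,dz\Big|+\int_E\frac{d_t(z)\,dz}{(|x-z|+d_t(z))^3}+(\M\chi_E(x))^{1/3}.
\]
Then
\begin{equation}\label{hBound}
\|h\|_{L_4}\lesssim|F|^{1/4}.
\end{equation}
For the second and the fourth terms, this follows from the~$L_q$ boundedness of the maximal singular integral and of~$\M$, see~\cite{Stein}. The third term is a Marcinkiewicz integral: its pairing with a function~$\varphi\geq0$ is at most~$C\int_E\M\varphi$.

\paragraph{Near-contact sets.}
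We will consider maxima over very irregular sets. The next lemma says that the near-maximizers are usually close to one another.

\begin{Le}\label{Contact}
Let~$A$ be compact, let~$P\colon A\to\R^k$ and~$c\colon A\to\R$ be continuous, $k\leq3$, and~$|P|\lesssim1$. Let~$S_\tau(q)$ be the set of~$y\in A$ at which~$\scalprod{q}{P(y)}+c(y)$ is within~$\tau$ of its maximum~$\varphi(q)$. For any smooth compactly supported probability density~$\nu$,
\[
\int\diam P(S_\tau(q))\,\nu(q)\,dq\lesssim\big(\tau\|\nabla\nu\|_{L_1}\big)^{1/2}.
\]
\end{Le}
\begin{proof}
If~$y,y'\in S_\tau(q)$ and~$\alpha>0$, then
\[
\alpha\,(P_i(y)-P_i(y'))\leq\varphi(q+\alpha e_i)+\varphi(q-\alpha e_i)-2\varphi(q)+2\tau.
\]
The function~$\varphi$ is Lipschitz, so the integral of its second difference against~$\nu$ is~$O(\alpha^2\|\nabla\nu\|_{L_1})$. It remains to optimize in~$\alpha$.
\end{proof}

\paragraph{The Bellman function for the distance.}
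Fix a smooth probability density~$\nu$ supported on the symmetric matrices with~$\frac12I\leq Q\leq2I$, and write~$|y|_Q^2=\scalprod{Qy}{y}$. For a closed set~$A$ and~$x\notin A$, let
\[
\Phi(x,A)=-\int\log\min_{y\in A}|y-x|_Q\;\nu(Q)\,dQ=\log\frac1{\dist(x,A)}+O(1).
\]
We use this function in two cases: the \emph{interior} case~$x\in F$, $A=F^c$, and the \emph{exterior} case~$x\notin\Omega$, $A=\partial\Omega$. In both of them,~$A\subset F^c$.

\begin{St}[Main inequality]\label{MainInequality}
Unless~$x$ is captured, the increment of~$\Phi(x,A)$ at an event is bounded from above by a predictable quantity~$\xi$ such that~$|\D[\xi]|\lesssim h(x)$. In addition,~$\D[\xi^2]\lesssim\sigma h(x)$ in the interior case and~$\D[\xi^2]\lesssim h(x)$ in the exterior case. In the exterior case, the constants do not depend on~$C_1$ and~$C_2$.
\end{St}
\begin{proof}
Let~$d=\dist(x,A)$. We have~$r/\eps\leq\dist(z,A)\leq|x-z|+d$. There are three kinds of events.

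\emph{Far events:~$|x-z|\geq100d$.} By~\eqref{Expansion}, for~$y\in B_{10d}(x)$,
\[
T(y)-T(x)=DT(x)(y-x)+O(d^2r^2|x-z|^{-3}).
\]
As~$T$ is a homeomorphism, the points outside this disc do not affect the minima in~$\Phi$. Neither do the newly captured particles, which end up in~$B_{11r}(z)$. A linear map~$B$ acts on~$\Phi$ through the substitution~$Q\mapsto B^{\top}QB$, and this substitution may be transferred to the smooth density~$\nu$. Hence,~$B\mapsto\Phi(Bx,BA)-\Phi(x,A)$ has a bounded~$C^2$ norm near~$I$, uniformly in~$x$ and~$A$. Let~$\ell$ be its differential at~$I$. We may take
\[
\xi=r^2\ell(DK(x-z))+Cr^2(r+d)|x-z|^{-3}.
\]
Since~$\ell$ does not depend on~$z$, the discrepancy of~$\xi$ is controlled by the last three terms of~$h$. The same is true for~$\xi^2\lesssim r^3|x-z|^{-3}$.

\emph{Intermediate events:~$d/2\leq|x-z|<100d$.} Here all the displacements are~$O(r)\leq d/100$, and the increment of~$\Phi$ is~$O(1)$. Let~$S_\tau(Q)$ be the set of~$y\in A$ at which~$|y-x|_Q$ is within~$\tau$ of its minimum. Let~$U_\tau(Q)$ be the~$\tau$-neighborhood of~$S_\tau(Q)$, and let~$\tau_Q(z)=\inf\{\tau\mid z\in U_\tau(Q)\}$. We claim that
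\begin{equation}\label{AreaOfContact}
\int|U_\tau(Q)|\,\nu(Q)\,dQ\lesssim\tau^{3/2}d^{1/2},\qquad\tau\leq d.
\end{equation}
Indeed, assume~$x=0$ and~$d=1$, and apply Lemma~\ref{Contact} to~$A\cap\bar B_{10}$, $P(y)=-y\otimes y$, and~$c=0$. The set~$S_\tau(Q)$ lies within~$C\tau$ of an ellipse. It is also contained in two discs of radius~$C\diam P(S_\tau(Q))$. These two facts yield~\eqref{AreaOfContact}.

Fix~$Q$. Suppose the new minimum is attained at~$T(y')$, $y'\in A$. Then~$y'\in S_{Cr}(Q)$. Since~$|y'-z|\geq r/\eps\geq Cr$, we have~$\tau_Q(z)\leq|y'-z|\lesssim d$. By~\eqref{Displ}, the minimum decreases by at most
\[
Cr^2(|y'-z|^{-1}+d^{-1})\lesssim r^2/\tau_Q(z).
\]
In the interior case, the minimum may also be attained at a newly captured particle. That particle is within~$2r/\eps$ of a point of~$A$ and at least~$d/4$ away from~$T(x)$. If the minimum decreases, then it decreases by~$O(r/\eps)$, and~$\tau_Q(z)\lesssim r/\eps$. This gives the same bound. Thus, we may take
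\[
\xi=C\min\Big(1,\ \frac{r^2}d\int\frac{\nu(Q)\,dQ}{\tau_Q(z)}\Big).
\]
With~$m=|E\cap B_{100d}(x)|$, the bound~\eqref{AreaOfContact} gives
\[
\D[\xi^2]\lesssim\D[\xi]\lesssim\frac1d\int_0^\infty\min(m,\tau^{3/2}d^{1/2})\,\frac{d\tau}{\tau^2}\lesssim\Big(\frac m{d^2}\Big)^{1/3}\lesssim h(x).
\]

\emph{Central events:~$|x-z|<d/2$.} They occur in the interior case only, and~$r$ is comparable to~$d$ for them. We may take~$\xi=C+g(y)$, where~$y\notin G$ is the local coordinate of~$x$, and~$\xi=0$ if~$y\in G$. By~\eqref{Change} and~\eqref{Dressed},~$\D[\xi]\lesssim1$ and~$\D[\xi^2]\lesssim\sigma$. It remains to note that~$h(x)\geq1$.
\end{proof}

Let~$x_t(a)$ be the position of the particle~$a$. Let~$\Phi^*(a)$ be the supremum of~$\log^+(1/\dist(x_t(a),A_t))$ over the times preceding its capture, and let~$\HH(a)=\int h_t(x_t(a))\,dt$. The proposition says that
\begin{equation}\label{Pathwise}
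\Phi^*(a)\leq C+\log^+\frac1{\dist(a,A_0)}+C\HH(a)+\sup_t|m_t(a)|,
\end{equation}
where the martingale~$m_t(a)$ is controlled by~\eqref{BDG}. The norms below are taken with respect to the product of the area and the probability. Since the flow preserves area,~\eqref{hBound} implies
\[
\|\HH\|_4\lesssim\int_0^{t_*}(\E|F_t|)^{1/4}dt.
\]
This is~$O(t_*)$, so~$\|\Phi^*\|_{L_2(B_1)}$ is bounded uniformly in~$\eta$. Consequently,
\begin{equation}\label{Frozen}
\sup_t\E\,|\{x\in F_t\mid d_t(x)\leq2\eta\}|=o(1).
\end{equation}
The discrepancy of~$|F|$ equals~$-\kappa|E|$. Therefore,
\begin{equation}\label{Mass}
\E|F_t|\leq\pi e^{-\kappa t}+o(1),\qquad\|\HH\|_4\lesssim\int_0^{t_*}(\E|F_t|)^{1/4}dt\lesssim\sigma
\end{equation}
for small~$\eta$, with constants independent of~$C_1$ and~$C_2$. We fix~$t_*$ so large that~$|F_{t_*}|\leq\pi\beta$ is likely. Now~\eqref{Pathwise} gives
\begin{equation}\label{Depth}
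\|\Phi^*\|_{L_2(B_1)}\lesssim\sigma.
\end{equation}
A captured particle satisfies~$\log(1/r(a))\leq\Phi^*(a)+C$, so~\eqref{Gap} is likely.

Let~$R=10\sqrt\sigma$. By~\eqref{Flat}, a particle with~$|a|\geq R$ stays outside~$B_{|a|/2}$. On~$B_R\setminus B_1$, H\"older's inequality yields
\[
\big\|\sup|m_t|\big\|_2^2\lesssim\|\HH\|_1\lesssim\sigma^{7/4},\qquad\|\HH\|_2\lesssim\sigma^{5/4},\qquad\|1+\Phi^*\|_2\lesssim\sigma^{5/4}.
\]
Only the particles that end up in~$B_3$ contribute to the first integral in~\eqref{Exterior}. They occupy a set of area~$9\pi$, and the integral of~$\HH^2$ over this set is at most~$C(\int\HH^4)^{1/2}$. By~\eqref{Pathwise}, the expectation of the first integral in~\eqref{Exterior} is~$O(\sigma^2)$, with a constant independent of~$C_2$. We choose~$C_2$ so that the first bound in~\eqref{Exterior} is likely for~$w'$.

\paragraph{Estimates for~$\N$.}
Consider an event for which the local coordinate of the particle satisfies~$|y|\geq10$. This is always so in the exterior case. Then~$|x-z|\gtrsim d=\dist(x,A)$, and the particle stays at least~$|x-z|/2$ away from the vortex. The contribution of the event to the integral in~$\N$ is at most~$\xi=Cr^2|x-z|^{-2}$. Splitting~$E\subset B_2$ into dyadic annuli around~$x$, we get
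\[
\D[\xi]\lesssim\Big(1+\log^+\frac1d\Big)h(x),\qquad\D[\xi^2]\lesssim h(x).
\]
Thus, these events contribute at most~$C(1+\Phi^*)(1+\HH)$ plus a martingale to~$\N$. The~$L_{4/3}(B_R)$ norm of this contribution is~$O(\sigma^{9/4})$. For~$|a|\geq R$, we have~$\N(a)\lesssim\sigma|a|^{-2}$. Hence, the second bound in~\eqref{Exterior} is likely.

An event with~$y\in B_{10}\setminus G$ adds at most~$\N^{\tilde p}(y)$ to the integral in~$\N$, and its contribution to the supremum is at most~$\N^{\tilde p}(y)+\Phi^*+C$. By~\eqref{Change} and~\eqref{Dressed}, the discrepancies of~$\N^{\tilde p}(y)$ and of its power~$4/3$ are~$O(\sigma^3h)$ and~$O(\sigma^4h)$, respectively. By~\eqref{BDG}, we obtain~$\|\N\|_{L_{4/3}(B_1)}\lesssim\sigma^4$. So,~\eqref{UI} is likely.

\paragraph{Stretching.}
Let~$V_t$ be the integral over~$a\in B_1$ of~$\log|L_t(a)e_1|$, where~$L_t(a)$ is the derivative of the flow at the time~$t$, frozen just before the capture. Let~$x\in F$, $d=d_t(x)>2\eta$, and let~$v$ be a unit vector. We compute the discrepancy of~$\log|DT(x)v|$. By~\eqref{Change}, \eqref{Lambda}, and~\eqref{Dressed}, the events with~$y\in B_{10}\setminus G$ contribute at least
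\[
\int_{B_{10}\setminus G}\big(\lambda(D\tilde T)-C\eps\log\|D\tilde T\|\big)\geq J/2-C.
\]
The events with~$|y|\geq10$ and~$|x-z|<100d$ contribute~$O(1)$, since~$|x-z|\gtrsim d$ for them. By~\eqref{FarVector}, the remaining events contribute~$O(h(x))$. If~$d\leq2\eta$, the same computation gives the lower bound~$-C\sigma^3-Ch(x)$. By~\eqref{hBound},~$\int_Fh\lesssim|F|$. Also,~$\D[r^2]=|E|\leq|F|$. Therefore, if~$J$ is sufficiently large, the discrepancy of
\[
V_t-\frac J4\sum r^2
\]
is at least~$-C\sigma^3|\{x\in F\mid d_t(x)\leq2\eta\}|$. The jumps of this process are~$O(r^2(\sigma^3+\log(1/r)))=O(r^{3/2})$, so its martingale part has variance~$O(\mu\sigma)$. By~\eqref{Frozen},~\eqref{Gain} is likely.

For~$x\in F$, let~$e(x)$ be a unit vector most expanded by the derivative at~$x$ of the inverse of the current flow. The integrand in~\eqref{Angle} does not exceed~$-\log|\scalprod{e^{i\theta}\mathbf n(y)}{e(x)}|$, where~$x=z+r(z)e^{i\theta}y$. For fixed~$y\in G$ and~$\theta$, the map~$z\mapsto x$ is injective and has Jacobian at least~$1/2$. Thus, the discrepancy of the integral in~\eqref{Angle} is at most
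\[
2\int_G\int_F\frac1{2\pi}\int_0^{2\pi}-\log|\scalprod{e^{i\theta}\mathbf n(y)}{e(x)}|\,d\theta\,dx\,dy\lesssim\kappa|F|.
\]
Since~$\kappa\lesssim1/\sigma$, it follows from~\eqref{Mass} that~\eqref{Angle} is likely.

\paragraph{The mean field.}
It remains to show that the process is not likely to stop before~$t_*$. Put
\[
\alpha=|F|/\pi,\quad f=\chi_F-\alpha\chi_{B_1},\quad\psi=f*\log|\cdot|,\quad v=K*f=\nabla^\perp\psi,\quad\bar u=K*\chi_{B_1}.
\]
Our next Bellman function is~$\mathcal E=\|v\|_{L_2}^2=-2\pi\int\psi f$. It vanishes at~$t=0$. The field~$v$ has a bounded~$C^{1/2}$ norm, whence~$\|v\|_{L_\infty}\lesssim\|v\|_{L_2}^{1/3}$.

Let~$f'$ be the increment of~$f$ at an event. It has mean zero. By~\eqref{Displ},~$|\int\varphi f'|\lesssim r^2\|\nabla\varphi\|_{L_\infty}$ for any~$\varphi$. Taking~$\varphi=f'*\log|\cdot|$ and applying the same interpolation, we get~$\|K*f'\|_{L_2}^2\lesssim r^{12/5}$. Next, by~\eqref{Integrated},
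\[
\int\psi f'=r^2\Big(\int_F\nabla\psi(x)\cdot K(x-z)\,dx-\kappa\psi(z)+\frac\kappa\pi\int_{B_1}\psi\Big)+O(r^{5/2}).
\]
The increment of~$\mathcal E$ equals~$-4\pi\int\psi f'+\|K*f'\|_{L_2}^2$. So, its discrepancy is
\[
-4\pi\int_F\nabla\psi\cdot(v+\alpha\bar u)-2\kappa\mathcal E+O\big(\mu^{2/5}|F|+|F\setminus E|\big).
\]
Here~$\nabla\psi\cdot v=0$. Since~$\Div(\chi_{B_1}\bar u)=0$ and~$\bar u$ is Lipschitz and divergence free,
\[
\int_F\nabla\psi\cdot\bar u=\frac1{2\pi}\int\Delta\psi\;\nabla\psi\cdot\bar u=-\frac1{2\pi}\int\scalprod{D\bar u\,\nabla\psi}{\nabla\psi}=O(\mathcal E).
\]
Thus, the non-negative process~$\mathcal E_t\exp(-C\int_0^t\alpha)$ has drift at most~$C\mu^{2/5}|F|+C|F\setminus E|$. By~\eqref{Mass} and the maximal inequality, it is likely that~$\int\alpha\,dt\lesssim\sigma$ and likely that this process stays below~$C\sigma\mu^{2/5}$. The constants here do not depend on~$C_1$ and~$C_2$. We choose~$C_1\geq100$ so large that these two assertions imply~$\sup_t\|v\|_{L_\infty}\leq e^{-\sigma}$. Since also~$\|v\|_{L_\infty}\lesssim|F|^{1/2}$, they imply
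\begin{equation}\label{MeanField}
\|v\|_{L_\infty}\lesssim e^{-\sigma/2}|F|^{1/4}\quad\text{for all }t.
\end{equation}

\paragraph{Confinement.}
Let~$\nu'$ be a smooth probability density on~$B_{\sigma^{-2}}$ with~$\|\nabla\nu'\|_{L_1}\lesssim\sigma^2$. The last Bellman function is
\[
\Psi=\int\max_{y\in\partial\Omega}|y-b|\;\nu'(b)\,db.
\]
It differs from~$\max_\Omega|y|$ by at most~$\sigma^{-2}$. Define~$S_\tau(b)$, $U_\tau(b)$, and~$\tau_b(z)$ as before, now for the maximum of~$|y-b|$ over~$\partial\Omega$. We apply Lemma~\ref{Contact} with~$P(y)=-2y$ and~$c(y)=|y|^2$. The set~$S_\tau(b)$ lies in an annulus of width~$\tau$, so
\begin{equation}\label{SecondContact}
\int\diam S_\tau(b)\,\nu'(b)\,db\lesssim\sigma\tau^{1/2},\qquad\int|U_\tau(b)|\,\nu'(b)\,db\lesssim\sigma\tau^{3/2},\qquad\tau\leq1.
\end{equation}
Let~$y_b$ be a maximizer, chosen measurably, and let~$n_b=(y_b-b)/|y_b-b|$. Let~$T(y')$ be a maximizer after the event. Then~$y'\in S_{Cr}(b)\subset S_\mu(b)$ and~$\tau_b(z)\leq|y'-z|$. Put~$\varrho=\mu^{1/8}$ and~$K_\varrho(x)=x^\perp/\max(|x|,\varrho)^2$. This kernel has the Lipschitz constant~$O(\varrho^{-2})$. By~\eqref{Expansion}, the increment of the maximum is at most
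\[
|T(y')-b|-|y'-b|\leq r^2\scalprod{n_b}{K_\varrho(y_b-z)}+Cr^2\Big(\frac{\diam S_\mu(b)+\mu}{\varrho^2}+\frac{\chi_{\{\tau_b(z)<\varrho\}}}{\tau_b(z)}\Big).
\]
Let~$\xi_1$ and~$\xi_2$ be the averages of the two summands with respect to~$\nu'$. By~\eqref{SecondContact},
\[
\D[\xi_2]\lesssim\sigma\mu^{1/4}|F|+\int_0^{2\varrho}\min(|F|,\sigma\tau^{3/2})\,\frac{d\tau}{\tau^2}\lesssim\sigma\mu^{1/64}|F|^{1/4}.
\]
Further,~$K*\chi_F=v+\alpha\bar u$, and~$\scalprod{n_b}{\bar u(y_b)}=O(\sigma^{-2})$ because~$\bar u(y)\perp y$. Hence,
\[
|\D[\xi_1]|\lesssim\|v\|_{L_\infty}+\sigma^{-2}|F|+|F\setminus E|^{1/2}+\varrho^{1/2}|F|^{1/4},\qquad\D[\xi_1^2]\lesssim\mu|F|.
\]
We use~\eqref{Frozen}, \eqref{Mass}, \eqref{MeanField}, the bound~\eqref{BDG} for~$\xi_1$, and Markov's inequality for~$\xi_2\geq0$. After adding four more likely assertions, we obtain~$\sup_t\Psi_t\leq1+O(1/\sigma)$. Then~$\Omega_t$ never leaves~$B_{3/2}$, the process runs until~$t_*$, and the captured area is at least~$\pi(1-\beta)$.\qed

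\section{Non-uniqueness}\label{S6}
We construct admissible words~$w_n$, together with sets~$\Pi_n\subset\bar B_1$ and measure preserving involutions~$a\mapsto a^*$ of~$\Pi_n$ that have almost no fixed points. Let~$w_0$ be the single twist~$(0,\sigma)$, $\Pi_0=\bar B_1$, and~$a^*=-a$.

Given~$w_n$, we form~$\tilde p$ with~$w=w_n$. The natural identification of each~$G_j$ with~$\bar B_1$ transfers~$\Pi_n$ and its involution to a subset of~$G$, where we denote the involution by~$y\mapsto y^*$. Let~$\mathbf n(y)$ be the direction of~$y-y^*$ on this subset, and let it be constant elsewhere. We apply Theorem~\ref{Step} with~$\beta=2^{-n}e^{-\sigma}$ and put~$w_{n+1}=w'$. The set~$\Pi_{n+1}$ consists of the captured particles whose local coordinate belongs to the said subset. The partner~$a^*$ is the particle captured by the same event with the local coordinate~$y^*$. By~\eqref{Flat},~$|w_n|\geq\sigma/2$ for all~$n$, so the words remain admissible. Similarly,~$|B_1\setminus\Pi_n|\lesssim e^{-\sigma}$.

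The word~$w_{n+1}$ is a concatenation of copies of~$w_n$. Their dilation factors~$\varrho=r\rho_j\leq1/2$ satisfy, by~\eqref{Flat} and~\eqref{Gap},
\begin{equation}\label{Entropy}
\sum\varrho^2\leq1,\qquad\sum\varrho^2\log\frac1\varrho\leq C\sigma+C_p+\log\sigma\lesssim\sigma.
\end{equation}
In particular, for each~$a\in\Pi_n$ there is a time~$s_n(a)=s_n(a^*)$, the start of a copy of~$w_0$, at which the particles~$a$ and~$a^*$ are within~$2^{1-n}$ of each other. Nevertheless, they often start far apart.

\begin{St}\label{Separation}
We have~$\limsup_{n\to\infty}\int_{\Pi_n}|a-a^*|^2da>0$.
\end{St}
\begin{proof}
Let~$W_n=\int_{\Pi_n}\log(|a-a^*|/2)\,da\leq0$. For~$a\in\Pi_{n+1}$, let~$x$ and~$x^*$ be the positions of~$a$ and~$a^*$ just before their capture, and let~$b,b^*\in\Pi_n$ be the corresponding pair for~$w_n$. By Lemma~\ref{Substitution}, the ratio~$|x-x^*|/(\varrho|b-b^*|)$ lies between~$C_p^{-1}$ and~$C_p$. Thus,~$|x-x^*|\leq|b-b^*|$, and~\eqref{Entropy} gives
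\begin{equation}\label{Before}
\int_{\Pi_{n+1}}\log\frac{|x-x^*|}2\,da\geq W_n-C\sigma.
\end{equation}
Together with~\eqref{Crude} and~\eqref{UI}, this shows that all the~$W_n$ are finite.

Assume the proposition is false. Then~$|b-b^*|\to0$ in measure as~$n\to\infty$, and so does~$|x-x^*|$. Call~$a$ \emph{bad} if~$\N(a)>k$ or~$|x-x^*|>\delta(k)$. By~\eqref{UI}, we may choose~$k$ so that the integral of~$\N$ over the bad set is at most one for all large~$n$. By Lemma~\ref{Linearization},
\[
\log|a-a^*|\geq\log|x-x^*|+\log|L(a)^{-1}e^{i\theta(a)}\mathbf n(y(a))|-\log2-6\N(a)\chi_{\mathrm{bad}}(a).
\]
The bounds~\eqref{Crude} and~\eqref{UI} also show that the integral of~$\log\|L\|$ over~$B_1\setminus\Pi_{n+1}$ is at most~$C\sigma^5e^{-\sigma/4}\leq1$. We integrate the last display and apply~\eqref{Gain}, \eqref{Angle}, and~\eqref{Before}:
\[
W_{n+1}\geq W_n+(J/8-C)\sigma\quad\text{for all large }n.
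\]
The constant~$C$ does not depend on~$J$. We choose~$J>8C$ and arrive at a contradiction with~$W_n\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Let~$z_n=z^{w_n}$, extended by zero to~$[0,\sigma]$. This sequence is precompact in~$L_1(0,\sigma)$. Indeed, for~$k\leq n$, the word~$w_n$ is a concatenation of copies of~$w_{n-k}$ with dilation factors~$\varrho\leq2^{-k}$. By~\eqref{Entropy}, they satisfy~$\sum\varrho^2\leq1$ and~$\sum\varrho^2\log(1/\varrho)\lesssim k\sigma$. The oscillation of~$z_n$ on each copy is at most~$2^{2-k}$. The copies with~$\varrho<\delta$ have the total duration~$O(k\sigma^2/\log(1/\delta))$, and there are at most~$\delta^{-2}$ other copies. Hence, the~$z_n$ are uniformly approximated in~$L_1$ by bounded step functions with a bounded number of steps.

Put~$f_n(a)=\scalprod{a-a^*}{e}\chi_{\Pi_n}(a)$. By Proposition~\ref{Separation}, we may choose~$e\in\{e_1,e_2\}$ and a subsequence such that
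\[
\int f_n(a)\scalprod{a}{e}\,da=\frac12\int f_n^2\geq c>0.
\]
Define~$\rho_n$ by
\[
\rho_n(s,X_s^{w_n}(a))=f_n(a)\chi_{\{s<s_n(a)\}},
\]
and by zero for~$s>|w_n|$. These functions are bounded by~$2$ and supported in~$\bar B_2$. Let~$u_n(s,x)=K(x-z_n(s))$. For any~$\varphi\in C_0^\infty(\R\times\R^2)$,
\[
\int_0^\sigma\!\!\int\rho_n(\partial_s\varphi+u_n\cdot\nabla\varphi)+\int f_n\varphi(0,\cdot)=\int_{\Pi_n}f_n(a)\,\varphi\big(s_n(a),X^{w_n}_{s_n(a)}(a)\big)\,da.
\]
Since~$f_n(a^*)=-f_n(a)$, the right hand side is~$O(2^{-n}\|\nabla\varphi\|_{L_\infty})$. We pass to a further subsequence along which~$z_n\to z$ in~$L_1$, while~$\rho_n\to\rho$ and~$f_n\to f$ weakly$^*$ in~$L_\infty$. Then~$u_n\to u=K(x-z(s))$ in~$L_{1,\mathrm{loc}}$, and
\[
\int_0^\sigma\!\!\int\rho\,(\partial_s\varphi+u\cdot\nabla\varphi)+\int f\varphi(0,\cdot)=0
\]
for all~$\varphi$, including those that do not vanish at~$s=\sigma$. Thus,~$\rho$ is a bounded solution with the initial value~$f\neq0$ and the final value zero. In particular,~$\rho\ne0$.

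The reversal of time and the reflection of the plane each change the sign of the vortex. Therefore, the function~$\rho(\sigma(1-s),\sqrt\sigma\,\bar x)$ is a non-zero solution of~\eqref{Transport} on~$[0,1]$ for the path~$\sigma^{-1/2}\overline{z(\sigma(1-s))}$.
\end{proof}

\begin{Cor}
Let~$z$ be the path from Theorem~\ref{Main}. The set of points~$a$ for which the problem
\[
\dot x=K(x-z(s)),\qquad x(0)=a,
\]
has more than one absolutely continuous solution on~$[0,1]$ is not a Lebesgue null set.
\end{Cor}
\begin{proof}
Let~$\rho$ be the solution from Theorem~\ref{Main}, normalized by~$|\rho|\leq1$. The flow is smooth near a sufficiently large circle. Let~$O_s$ be the domain bounded by the image of this circle; it contains the support of~$\rho$. Then~$\chi_{O_s}$ and~$\chi_{O_s}+\rho$ are distinct non-negative solutions of the continuity equation with the same initial value. The field lies in~$L_\infty(L_{3/2,\mathrm{loc}})$. By the superposition principle~\cite[Theorem~8.2.1]{AGS}, each of the two solutions is the family of time marginals of a measure on the integral curves. If the curve were unique for almost every initial point, these measures would coincide.
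\end{proof}

The vortices in our construction act one at a time, and the resulting field has locally infinite energy. Vortex sheets of bounded strength generate much tamer fields. We expect that this does not restore uniqueness, though our argument does not show it.

\begin{Conj}
There exists a bounded field~$u=K*\omega$, where~$\omega(s)$ are non-negative measures of uniformly bounded mass, for which~\eqref{Transport} has a non-zero bounded solution.
\end{Conj}

\begin{thebibliography}{99}
\bibitem{Aiz} M. Aizenman, \emph{On vector fields as generators of flows: a counterexample to Nelson's conjecture}, Ann. of Math. \textbf{107} (1978).
\bibitem{Amb} L. Ambrosio, \emph{Transport equation and Cauchy problem for BV vector fields}, Invent. Math. \textbf{158} (2004).
\bibitem{AC} L. Ambrosio and G. Crippa, \emph{Continuity equations and ODE flows with non-smooth velocity}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{144} (2014).
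\bibitem{AGS} L. Ambrosio, N. Gigli, and G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.
\bibitem{Aref} H. Aref, \emph{Stirring by chaotic advection}, J. Fluid Mech. \textbf{143} (1984).
\bibitem{AB} A. Avila and J. Bochi, \emph{A formula with some applications to the theory of Lyapunov exponents}, Israel J. Math. \textbf{131} (2002).
\bibitem{BRC} A. Bou-Rabee and W. Cooperman, \emph{Superexponential mixing with shears and rotations}, arXiv:2612.03858.
\bibitem{BC} F. Bouchut and G. Crippa, \emph{Lagrangian flows for vector fields with gradient given by a singular integral}, J. Hyperbolic Differ. Equ. \textbf{10} (2013).
\bibitem{Brenier} Y. Brenier, \emph{Convergence of the Vlasov--Poisson system to the incompressible Euler equations}, Comm. Partial Differential Equations \textbf{25} (2000).
\bibitem{Bre} A. Bressan, \emph{A lemma and a conjecture on the cost of rearrangements}, Rend. Sem. Mat. Univ. Padova \textbf{110} (2003).
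\bibitem{Coo} W. Cooperman, \emph{Exponential mixing by shear flows}, SIAM J. Math. Anal. \textbf{55} (2023).
\bibitem{CDL} G. Crippa and C. De Lellis, \emph{Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. \textbf{616} (2008).
\bibitem{CLMN} G. Crippa, M. C. Lopes Filho, E. Miot, and H. J. Nussenzveig Lopes, \emph{Flows of vector fields with point singularities and the vortex-wave system}, Discrete Contin. Dyn. Syst. \textbf{36} (2016).
\bibitem{CNSS} G. Crippa, C. Nobili, C. Seis, and S. Spirito, \emph{Eulerian and Lagrangian solutions to the continuity and Euler equations with $L^1$ vorticity}, SIAM J. Math. Anal. \textbf{49} (2017).
\bibitem{Del} J.-M. Delort, \emph{Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc. \textbf{4} (1991).
\bibitem{Dep} N. Depauw, \emph{Non unicit\'e des solutions born\'ees pour un champ de vecteurs BV en dehors d'un hyperplan}, C. R. Math. Acad. Sci. Paris \textbf{337} (2003).
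\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989).
\bibitem{Fur} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. \textbf{108} (1963).
\bibitem{HS} L. Huysmans and A. R. Said, \emph{Mixing estimates for passive scalar transport by BV vector fields}, arXiv:2504.03023.
\bibitem{LM} C. Lacave and E. Miot, \emph{Uniqueness for the vortex-wave system when the vorticity is constant near the point vortex}, SIAM J. Math. Anal. \textbf{41} (2009).
\bibitem{MiSh} E. Miot and N. Sharples, \emph{On solutions of the transport equation in the presence of singularities}, Trans. Amer. Math. Soc. \textbf{375} (2022).
\bibitem{MoSz} S. Modena and L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness for the transport equation with Sobolev vector fields}, Ann. PDE \textbf{4} (2018).
\bibitem{Ng} Q.-H. Nguyen, \emph{Quantitative estimates for regular Lagrangian flows with BV vector fields}, Comm. Pure Appl. Math. \textbf{74} (2021).
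\bibitem{Stein} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.
\bibitem{Sto} D. Stolyarov, \emph{Trace inequalities for Sobolev martingales}, arXiv:2211.13456.
\end{thebibliography}

\end{document}
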